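\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\renewcommand{\Pr}{\mathbb{P}}
\DeclareMathOperator{\Ex}{\mathbb{E}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Existence of rigid combinatorial structures\\ at the optimal threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kuperberg, Lovett and Peled gave conditions on a $d$-dimensional space of
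functions on a finite set under which a small subset has exactly the same
averages as the whole set. We find the threshold in their theorem up to a
universal constant. Suppose that the space has a transitive symmetry group and
that its orthogonal complement is spanned by integer vectors of $\ell_1$ norm
at most $\ell$. Then the divisibility condition suffices as soon as the subset
and its complement have at least $C\ell d\min\{d,\log(2K)/\log\ell\}$ elements,
where $K$ bounds the rows of an integer basis. In particular no boundedness
hypothesis is needed, and examples show that both terms of the minimum are
attained. One consequence is that simple $t$-$(v,k,\lambda)$ designs exist, for
every $v$, for all admissible $\lambda$ at distance at least
$C2^t\binom kt\log(ek/t)$ from the extreme values. The proof turns a
singularity of an auxiliary polynomial into a lattice covering by its Newton
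polytope.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the framework of Kuperberg, Lovett and Peled \cite{KLP12,KLP17} for
orthogonal arrays, $t$-designs, $t$-wise permutations and similar objects.
Throughout, $B$ is a finite set and $V\subset\Q^B$ is a space of dimension $d$
that contains the constant functions. A non-empty set $T\subset B$ is a
\emph{solution} if
\begin{equation}\label{eq:def}
\frac1{|T|}\sum_{b\in T}f(b)=\frac1{|B|}\sum_{b\in B}f(b)
\quad\text{for all }f\in V.
\end{equation}
Call an integer $N$ \emph{admissible} if \eqref{eq:def} can be satisfied with
$|T|=N$ when the elements of $T$ may have arbitrary integer multiplicities,
positive or negative. The question is how large an admissible $N$ must be to
guarantee a solution of size $N$.

The main theorem of \cite{KLP12} gives a polynomial bound under four
hypotheses: divisibility, boundedness, symmetry and isolation. Its strongest
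published form is \cite[Theorem~2.4]{KLP17}. There $V$ has a transitive
symmetry group and an integer basis with entries of absolute value at most
$c_2$, and $V^\perp$ is spanned by integer vectors of $\ell_1$ norm at most
$c_3$. The conclusion is that an admissible $N$ is the size of a solution if
\begin{equation}\label{eq:old}
\min(N,|B|-N)\ge C\,c_2\,c_3^2\,d^6\log^6(2c_3d).
\end{equation}
Here and below, $C$ and $c$ denote positive universal constants and logarithms
are natural. Our main theorem, Theorem~\ref{thm:main}, implies that
\eqref{eq:old} can be replaced by
\begin{equation}\label{eq:new}
\min(N,|B|-N)\ge C\,c_3\,d\,\min\Big\{d,\ \frac{\log(2c_2d)}{\log c_3}\Big\}.
\end{equation}
Thus $Cc_3d^2$ always suffices, and the boundedness hypothesis can be dropped.
When boundedness is measured by the norms of rows, as in \cite{KLP12}, our
bound is optimal up to the value of $C$ (Theorem~\ref{thm:sharp}). No
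logarithm of the dimension is lost: for rows and relations of bounded norm, the
threshold is linear in $d$. We also show that under symmetry alone, the
smallest solution is at most polynomially larger than $d$ and the smallest
signed solution (Theorem~\ref{thm:signed}).

We first describe what the main theorem gives for the three families treated
in \cite{KLP12}.

\subsection{Orthogonal arrays}

An orthogonal array of strength $t$ is a set $T\subset[q]^n$ on which any $t$
coordinates are uniform and independent. Arrays of size $(Cqn/t)^{Ct}$ were
obtained in \cite{KLP17}.

\begin{thm}[Orthogonal arrays]\label{thm:OA}
Let $q\ge2$ and $1\le t\le n$. An orthogonal array $T\subset[q]^n$ of strength
$t$ and size $N$ exists whenever $q^t$ divides $N$ and
$\min(N,q^n-N)\ge C2^t\log(en/t)\sum_{i\le t}\binom ni(q-1)^i$.
\end{thm}

\subsection{Designs}

A simple $t$-$(v,k,\lambda)$ design is a set of $k$-subsets of $[v]$ that
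covers every $t$-subset exactly $\lambda$ times. The divisibility conditions
for such a design are sufficient when $v$ is large enough in terms of $k$ and
$t$ \cite{Kee,GKLO}. For general $v$, the result of \cite{KLP17} needs
$\lambda$ to be at least $(Cv/t)^{Ct}$ away from its extreme values. Our bound
does not involve $v$.

\begin{thm}[Designs]\label{thm:designs}
Let $1\le t\le k\le v$, and suppose that $\binom{k-i}{t-i}$ divides
$\lambda\binom{v-i}{t-i}$ for $0\le i\le t$. A simple $t$-$(v,k,\lambda)$
design exists whenever
\[
\min\Big(\lambda,\ \binom{v-t}{k-t}-\lambda\Big)\ge C2^t\binom kt\log(ek/t).
\]
\end{thm}

\subsection{Permutations}

A $t$-wise permutation is a set $T\subset S_n$ that maps each $t$-tuple of
distinct points to all such tuples equally often. Examples of size $(Cn)^{Ct}$
were obtained in \cite{KLP17}.

\begin{thm}[Permutations]\label{thm:perms}
Let $t\ge1$ and $n\ge2t+2$. A $t$-wise permutation of size $N$ exists for every
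admissible $N$ with $\min(N,n!-N)\ge C2^t\,t!\binom nt^2\log(en/t)$.
\end{thm}

\subsection{Proof overview}

An integer strictly between $-1$ and $2$ is $0$ or $1$. We therefore look for a
point of the open cube $(-1,2)^B$ in a given coset of the lattice
$\Lambda=V^\perp\cap\Z^B$, which has rank $D=|B|-d$. It is enough to place
inside the cube a polytope whose translates by $\Lambda$ cover the relevant
coset of $V^\perp$.

Our polytope is the Newton polytope of a product of fractional powers of
polynomials in variables $(x_b)_{b\in B}$. Suppose that the product vanishes to
order exactly $D$ at $(1,\dots,1)$, and that this singularity is mild in the
sense of being log canonical. Then H\"ormander's $L^2$ estimate shows that the
polytope covers. It fits inside the cube if the total degree is less than
$|B|+N$ and the degree in each variable is not much more than $9/4$.

The product is built in four steps. Linear algebra attaches to each set
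$S\subset B$ a multilinear polynomial of degree $|S|$ which typically vanishes
to order almost $|S|$. Averaging over a random $S$ gives a log canonical
product of degree $|B|$ whose order of vanishing is within $O(d\log 2K)$ of
$|B|$, however large $B$ is. Polynomials in a few variables reduce the
shortfall from $D$ to $O(d\log(2K)/\log\ell)$. The binomials of short relations
remove the rest, at a cost of $\ell$ per unit. Finally, log canonicity survives
geometric means, so the symmetry group spreads the cost evenly over $B$.

\subsection{Related work}

The theorem of \cite{KLP17} has been applied to subspace designs \cite{FLV} and
ordered orthogonal arrays \cite{SW}, and extended to large sets \cite{LRV}. It
rests on a local central limit theorem, which also counts the solutions. Our
argument gives existence only.

Our tools come from elsewhere. Producing a holomorphic function from a weight
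with an isolated non-integrable point is the method of H\"ormander, Bombieri
and Nadel \cite{Hor,Bom,Nad}, and Lemma~\ref{lem:cover} is a toric instance of
it. Cutting a singular locus down to a point is the strategy used for Fujita's
conjecture \cite{AS,Kaw}. Orders of vanishing on toric varieties were related
to the geometry of numbers by Ambro and Ito \cite{AI}. Our first step combines
the linear algebra of inclusion matrices and standard monomials \cite{FP,ARS}
with an average over a basis, as in the basis type divisors of \cite{FO}. The
proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL} suggested
looking for a convex invariant in place of a union bound.
Lemma~\ref{lem:bounded} uses the standard semistability argument for lattices
\cite{Gra}.

\subsection{Paper organization}

Section~\ref{sec:main} states the general results, and Section~\ref{sec:apps}
derives the three theorems above. The upper bounds are proved in
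Section~\ref{sec:proof} and the lower bounds in Section~\ref{sec:sharp}.
Section~\ref{sec:summary} lists what remains open.

\section{Main Theorem}\label{sec:main}

Let $V^\perp$ be the orthogonal complement of $V$ in $\R^B$. The elements of
$\Lambda=V^\perp\cap\Z^B$ are called \emph{relations}. Write $\one$ for the
all-ones vector and $1_T$ for the indicator vector of $T$. A \emph{signed
solution of size $N$} is a vector $y\in\Z^B$ with
$y-\frac N{|B|}\one\in V^\perp$. So $N$ is admissible when such a $y$ exists,
and $T$ is a solution when $1_T$ is a signed solution.

Let $G$ be the group of permutations of $B$ that preserve $V$. An \emph{integer
basis} is a basis $(\phi_a)_{a\in A}$ of $V$ consisting of integer-valued
functions, and its \emph{rows} are the vectors $\phi(b)=(\phi_a(b))_{a\in A}$.
We let $K$ be any number such that some integer basis has
$\|\phi(b)\|_2\le K$ for all $b$. Such a number always exists, and $K\ge1$.

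\begin{thm}[Main Theorem]\label{thm:main}
Suppose that the following hold, with $\ell\ge2$.
\begin{description}
\item[Symmetry:] $G$ is transitive on $B$.
\item[Short relations:] $V^\perp$ is spanned by relations of $\ell_1$ norm at
most $\ell$.
\end{description}
Then there is a solution of size $N$ for every admissible $N$ with
\begin{equation}\label{eq:main}
\min(N,|B|-N)\ge C\,\ell\,d\,\min\Big\{d,\ \frac{\log(2K)}{\log\ell}\Big\}.
\end{equation}
\end{thm}

Taking $\ell=c_3$ and $K=c_2\sqrt d$ gives \eqref{eq:new}. We also compare
with \cite[Theorem~2.1]{KLP12}, in the notation of that theorem. There $K=c_1$,
and for each $a$ there is an isolating vector $\gamma_a\in\Z^B$ with
$\phi(\gamma_a)=me_a$ and $\|\gamma_a\|_2\le c_3$. The relations
$me_b-\sum_a\phi_a(b)\gamma_a$ span $V^\perp$, so we may take
$\ell=m+c_1^2c_3^2$, and all multiples of $c_0m$ are admissible. The threshold,
which exceeds $|A|^6c_1^6c_2^3c_3^6$ in \cite{KLP12}, becomes
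$C|A|(m+c_1^2c_3^2)$. One isolating vector for each $a$ is enough.

The bound \eqref{eq:main} cannot be improved, whether $K$ is larger or much
smaller than $\ell$.

\begin{thm}[Sharpness]\label{thm:sharp}
Suppose that either
\begin{enumerate}[(i)]
\item $d\ge4$ and $K\ge\ell\ge12$; or
\item $K=2L$, $\ell=4nL^{n-1}$ and $d\ge2n^2$, where $L\ge4$ is even and
$n\ge2$ is a power of $2$.
\end{enumerate}
Then some space of dimension at most $d$ satisfies the hypotheses of
Theorem~\ref{thm:main} with these $K$ and $\ell$, and has an admissible $N$
with
\[
\min(N,|B|-N)\ge c\,\ell\,d\,\min\Big\{d,\ \frac{\log(2K)}{\log\ell}\Big\}
\]
that is not the size of any solution.
\end{thm}

At a polynomial cost, the hypothesis on relations can be replaced by a
necessary condition, namely that one short signed solution exists.

\begin{thm}[Symmetry alone]\label{thm:signed}
Suppose that $G$ is transitive, and put $s=d\min\{\log(2K),\,d\log(2d)\}$. If
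there is a signed solution of size $N_0>0$ and $\ell_1$ norm $\nu$, then there
is a solution of size $N$ for every multiple $N$ of $N_0$ with
$\min(N,|B|-N)\ge Cs(\nu+s)$.
\end{thm}

In particular, let $\nu$ be the least norm of a signed solution of positive
size. Then the smallest solution has size between $\nu$ and $O(s(\nu+s))$. If
$B$ is too small for the theorem to apply, this holds with $T=B$.

\section{Applications}\label{sec:apps}

In each case the symmetry hypothesis is clear, and we check that
$\ell=2^{t+1}$ works. A spanning set contains a basis, so any integer-valued
spanning set may be used to bound $d$ and $K$.

\begin{proof}[Proof of Theorem~\ref{thm:OA}]
Let $B=[q]^n$. As in \cite{KLP12}, $V$ is spanned by the indicators of the
events $b|_I=v$, where $|I|\le t$ and $v\in[q-1]^I$. Hence
$d=\sum_{i\le t}\binom ni(q-1)^i$, and we may take $K^2=(en/t)^t$. The space
$V^\perp\subset(\R^q)^{\otimes n}$ is spanned by the tensors with $t+1$ factors
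of the form $e_i-e_j$ and all other factors unit vectors. These have norm
$2^{t+1}$. The rows indexed by strings with at most $t$ symbols other than $q$
form a unitriangular matrix, so the rows generate $\Z^d$. The basis functions
have means $q^{-|I|}$, so every multiple of $q^t$ is admissible. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:designs}]
The hypothesis forces $t<k<v-t$. Let $B$ consist of the $k$-subsets of $[v]$,
and let $V$ be spanned by the indicators of containing a given $t$-subset. Then
$d\le\binom vt$, and we may take $K^2=\binom kt\le(ek/t)^t$. The relations are
spanned by vectors with $2^{t+1}$ non-zero entries, all equal to $\pm1$
\cite{GJ,GLL}. The divisibility conditions imply that
$N=\lambda\binom vt/\binom kt$ is admissible \cite{GJ,Wil}. Now apply
Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perms}]
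Let $B=S_n$, and let $V$ be spanned by the indicators of extending a given
injection from a $t$-subset of $[n]$ to $[n]$. Then $d\le t!\binom nt^2$, and
we may take $K^2=\binom nt$. By Young's rule, $V^\perp$ is the sum of the
blocks of $\R[S_n]$ indexed by the partitions $\mu$ with $\mu_1<n-t$. The
elements $\pi(1-\tau_1)\cdots(1-\tau_{t+1})$, where the $\tau_i$ are disjoint
transpositions, span a two-sided ideal. By Young's rule again, this ideal
contains the block of $\mu$ exactly when the conjugate of $\mu$ dominates
$(2^{t+1},1^{n-2t-2})$, that is, when $\mu_1<n-t$. So these elements span
$V^\perp$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Assume the two hypotheses of Theorem~\ref{thm:main}, and let $D=|B|-d$ be the
rank of $\Lambda$. If $D=0$ then no $N$ strictly between $0$ and $|B|$ is
admissible, so we assume $D\ge1$.

Let $g(k)$ be the number of classes modulo $\Lambda$ that contain a
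non-negative integer vector with sum at most $k$. We fix an integer $r\ge d$
and a number $H\ge6$ such that
\begin{equation}\label{eq:growth}
g(k)\le\big(H(1+k/r)\big)^r\quad\text{for all }k\ge0.
\end{equation}
One valid choice is $(r,H)=(d,6K^2)$. Indeed, the class of $y$ is determined by
$\sum_by_b\phi(b)\in\Z^d$, which has $\ell_1$ norm at most $kK^2$, and the
number of points of $\Z^d$ of norm at most $j$ is at most
$2^d\binom{j+d}d\le(2e(1+j/d))^d$. Since $1+x\le10e^{x/10}$, the bound
\eqref{eq:growth} implies
\begin{equation}\label{eq:growth2}
g(k)\le(10H)^re^{k/10}.
\end{equation}

A \emph{product} is a finite formal expression $F=\prod_if_i^{\kappa_i}$, where
the $f_i$ are non-zero complex Laurent polynomials and the $\kappa_i$ are
non-negative rationals. It is \emph{log canonical} (lc) at a point if, for every
$0<\tau<1$, the function $|F|^{-2\tau}=\prod|f_i|^{-2\tau\kappa_i}$ is
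integrable near that point. Unless we say otherwise, the point is $\one$.

Expand a Laurent polynomial $f(x)$ as a power series in $z=x-\one$. Let
$\init f$ be its lowest homogeneous part, $\mult f$ the degree of $\init f$,
and $\lead f$ the lexicographically smallest exponent vector in $\init f$. Let
$P(f)$ be the Newton polytope of $f$, the convex hull of its exponent vectors in
the variables $x$.

A non-zero polynomial in $(x_b)_{b\in B}$ is \emph{graded} if all its exponent
vectors are congruent modulo $\Lambda$. It is then homogeneous, since $V$
contains the constants. Its \emph{width} is $\wid f=\sum_b\deg_{x_b}f$, so
$\deg f\le\wid f$. A product is graded if all its factors are. We extend
$\mult$, $\lead$, $\deg$, $\wid$ and $P$ to products additively; for example,
$P(F)$ is the Minkowski sum $\sum\kappa_iP(f_i)$. We also put
$\init F=\prod(\init f_i)^{\kappa_i}$. The coordinates of $\lead F$ add up to
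$\mult F$.

The proof rests on five lemmas. The first says which products we want.

\begin{lemma}[Covering]\label{lem:cover}
Let $F$ be an lc product in $D$ variables with $\mult F=D$. Then
$P(F)+\Z^D=\R^D$.
\end{lemma}

The next three lemmas construct such a product. Inequalities between vectors
are coordinatewise.

\begin{lemma}[Multilinear factors]\label{lem:one}
There is a graded product $F_1$ with $\lead F_1\le\one$, $\deg F_1=|B|$,
$\wid F_1\le\frac94|B|$ and $\mult F_1\ge|B|-O(r\log H)$.
\end{lemma}

\begin{lemma}[Factors in few variables]\label{lem:two}
There is a graded product $F_2$ with $\wid F_2=O(\sqrt\ell\,r\log H)$,
$\lead(F_1F_2)\le\one$ and $\mult(F_1F_2)\ge|B|-r-2r\log(4H)/\log\ell$.
\end{lemma}

\begin{lemma}[Binomial factors]\label{lem:three}
Let $F$ be a graded product with $\lead F\le\one$. There is a graded product
$F_3$ with $\wid F_3\le\ell(D-\mult F)$ such that $FF_3$ is lc and
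$\mult(FF_3)=D$.
\end{lemma}

The last lemma makes a boundedness hypothesis unnecessary.

\begin{lemma}[Automatic boundedness]\label{lem:bounded}
The space $V$ has an integer basis whose entries have absolute value at most
$d^2\ell^d$.
\end{lemma}

We prove the lemmas in Sections~\ref{sec:cover}--\ref{sec:bounded} and combine
them in Section~\ref{sec:combine}.

\subsection{Covering by a Newton polytope}\label{sec:cover}

We use the following case of H\"ormander's theorem \cite[\S2.2]{Hor}.

\begin{fact}\label{fact:hor}
Let $\Omega\subset\C^D$ be a pseudoconvex open set. Let $\varphi$ be the sum of
a plurisubharmonic function and a smooth strictly plurisubharmonic function on
$\Omega$. Let $\chi$ be smooth and compactly supported, with
$\int|\bar\partial\chi|^2e^{-\varphi}<\infty$. Then
$\bar\partial u=\bar\partial\chi$ has a solution with
$\int_\Omega|u|^2e^{-\varphi}<\infty$.
\end{fact}

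\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Fix $v\in\R^D$ and $0<\eps<1$. On $\Omega=(\C\setminus\{0\})^D$ write
$\xi_j=\log|x_j|$, and set
\[
\varphi=2(1-\eps)\log|F|+2\eps D\log|x-\one|+\eps\log(1+|x|^2)
+2\ip{\one-v,\xi}.
\]
The last term is pluriharmonic, so $\varphi$ has the form required in
Fact~\ref{fact:hor}. Since $F$ is lc, the point $\one$ has a neighborhood $U$
such that $e^{-\varphi}$ is locally integrable on $U\setminus\{\one\}$. Since
$\mult F=D$, near $\one$ the function $e^{-\varphi}$ is at least a constant
times $|x-\one|^{-2D}$, which is not integrable.

Take $\chi$ supported in $U$ and equal to $1$ near $\one$, and let $u$ be given
by Fact~\ref{fact:hor}. Near $\one$ the function $u$ is holomorphic and
$|u|^2e^{-\varphi}$ is integrable, so $u(\one)=0$. Hence $h=\chi-u$ is
holomorphic on $\Omega$ and is not identically zero.

Let $\sigma(\xi)=\max\{\ip{w,\xi}:w\in P(F)\}$. By the triangle inequality,
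$\log|F|-\sigma(\xi)$ is bounded above. So for some number $A$ that does not
depend on $\eps$,
\[
\varphi\le\psi(\xi):=2\sigma(\xi)+2\ip{\one-v,\xi}+2A\eps|\xi|+A.
\]
As $\chi$ has compact support, it follows that $\int|h|^2e^{-\psi}<\infty$.
Let $x^y$ be a monomial that occurs in the Laurent series of $h$. The volume
element is $e^{2\ip{\one,\xi}}d\xi$ times the angular measure. Parseval's
identity on each torus $\{\xi=\mathrm{const}\}$ therefore gives
\[
\int_{\R^D}\exp\big(2\ip{y+v,\xi}-2\sigma(\xi)-2A\eps|\xi|\big)\,d\xi<\infty.
\]
The exponent is continuous and positively homogeneous in $\xi$, so it is nowhere
positive. This means that $y+v$ is within distance $A\eps$ of $P(F)$. Since
$\eps$ is arbitrary and $P(F)$ is compact, $v+\Z^D$ meets $P(F)$.
\end{proof}

\subsection{Multilinear factors}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Partition the subsets of $B$ according to the class of their indicator vector
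modulo $\Lambda$. Fix one part $\mathcal S$, and let $W$ be the span of the
monomials
\[
x^S=\prod_{b\in S}x_b=\sum_{J\subset S}z^J,\qquad S\in\mathcal S.
\]
Every non-zero $f\in W$ is graded and multilinear, so $\lead f=1_J$ for some
$J\subset B$. Let $\mathcal J$ be the family of sets $J$ that arise in this way.
Gaussian elimination gives $|\mathcal J|=\dim W=|\mathcal S|$. Every non-zero
$f\in W$ has a non-zero coefficient on some $z^J$ with $J\in\mathcal J$. Hence
the inclusion matrix between $\mathcal S$ and $\mathcal J$ is non-singular. A
non-zero term in the expansion of its determinant is a bijection
$S\mapsto J(S)$ from $\mathcal S$ to $\mathcal J$ with $J(S)\subset S$. Choose
$f_S\in W$ with $\lead f_S=1_{J(S)}$, and note that $\deg f_S=|S|$. Doing this
for every part defines $J(S)$ and $f_S$ for all $S\subset B$.

Let $\mu$ be the law of a random set $S$ that contains each element of $B$
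independently with probability $4/9$. Define
\[
F_1=\prod_{S\subset B}f_S^{\,9\mu(S)/4}.
\]
Then $\lead F_1=\frac94\Ex1_{J(S)}\le\frac94\Ex1_S=\one$. Likewise
$\deg F_1=\frac94\Ex|S|=|B|$ and $\wid F_1\le\frac94|B|$. With
$X=|S\setminus J(S)|$ we have $\mult F_1=|B|-\frac94\Ex X$.

To bound $\Ex X$, fix $J$ and $k$. The sets $S$ with $J(S)=J$ lie in distinct
parts, so their vectors $1_{S\setminus J}$ lie in distinct classes modulo
$\Lambda$. Hence at most $g(k)$ of these sets have $|S\setminus J|=k$, and each
of those has $\mu(S)=(4/5)^k\mu(J)$. Summing over $J$ and using
\eqref{eq:growth2},
\[
\Pr[X=k]\le g(k)(4/5)^k\le(10H)^re^{-0.12k}.
\]
So $\Ex e^{X/10}\le51(10H)^r$, and Jensen's inequality gives
$\Ex X=O(r\log H)$.
\end{proof}

\subsection{Factors in few variables}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Put $R=\lceil4e\sqrt\ell\,\rceil$ and
$n=\lfloor2r\log(4H)/\log\ell\rfloor+1$, so that $\ell^{n/2}>(4H)^r$. We first
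show that for every $I\subset B$ with $|I|=r+n$ there is a graded polynomial
$f_I$ in the variables $(x_b)_{b\in I}$ with
\begin{equation}\label{eq:ratio}
\mult f_I>0\quad\text{and}\quad\wid f_I\le R\mult f_I.
\end{equation}
By \eqref{eq:growth}, the vectors in $\{0,\dots,R-1\}^I$ fall into at most
$(HR(1+n/r))^r\le(HR)^re^n$ classes modulo $\Lambda$. One class therefore
contains at least
\[
(R/e)^nH^{-r}\ge4^n\ell^{n/2}H^{-r}>4^{r+n}
\]
of them. Vanishing to order $r+n$ at $\one$ imposes fewer than $4^{r+n}$ linear
conditions on a polynomial in $r+n$ variables. So some non-zero combination
$f_I$ of the monomials in this class has $\mult f_I\ge r+n$. Its width is at
most $R(r+n)$, which proves \eqref{eq:ratio}.

Start with $F=F_1$. As long as at least $r+n$ coordinates of $\lead F$ are less
than $1$, let $I$ consist of $r+n$ of them. Multiply $F$ by $f_I^\kappa$, where
$\kappa$ is the largest number that preserves $\lead F\le\one$. The vector
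$\lead f_I$ is non-zero and supported on $I$. Hence $\kappa$ is a positive
rational, and at least one more coordinate of $\lead F$ becomes $1$.

The process ends with $F=F_1F_2$ and $\mult F\ge|B|-(r+n-1)$. Since
$\mult F\le|B|$, Lemma~\ref{lem:one} gives $\mult F_2=O(r\log H)$. The bound on
$\wid F_2$ follows from \eqref{eq:ratio}.
\end{proof}

\subsection{Binomial factors}

We need two standard facts about lc singularities.

\begin{fact}[Semicontinuity]\label{fact:semi}
Give the coordinates $z_j$ positive integer weights. Let $F$ be a product of
non-negative rational powers of non-zero holomorphic germs at $0$, and let $F'$
be obtained by replacing each germ by its part of lowest weight. If $F'$ is lc
at $0$, then so is $F$.
\end{fact}

Indeed, by \cite[Theorem~0.2]{DK}, the supremum of the $\tau$ for which
$|h|^{-2\tau}$ is integrable near $0$ is lower semicontinuous in $h$ under
locally uniform convergence. Write $F=h^{1/k}$. Rescaling the coordinates does
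not change this supremum, and suitable rescalings of $h$ converge to its part
of lowest weight.

Next, let $F$ be a product of polynomials on $\C^D$. Let $\pi:Y\to\C^D$ be a
proper birational morphism from a smooth variety, and let $Z\subset Y$ be a
prime divisor. The \emph{log discrepancy} of $Z$ is
\[
a_Z(F)=1+\ord_Z(\operatorname{Jac}\pi)-\ord_Z(F\circ\pi).
\]
If $a_Z(F)=0$, the image $\pi(Z)$ is called an \emph{lc center} of $F$.

\begin{fact}[Log canonical centers]\label{fact:centers}
\begin{enumerate}[(a)]
\item Let $\pi$ be a log resolution of the factors of $F$. Then $F$ is lc at
$0$ if and only if $a_Z(F)\ge0$ for each of the finitely many prime divisors
$Z$ with $0\in\pi(Z)$ along which some factor vanishes \cite[\S3]{Kol}.
\item If $F$ is lc at every point, then every irreducible component of the
intersection of two lc centers is an lc center \cite[Proposition~1.5]{Kaw}.
\end{enumerate}
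\end{fact}

\begin{claim}\label{cl:complete}
Let $Q$ be a product of homogeneous polynomials in $u_1,\dots,u_D$ that is lc
at $0$. There are rationals $t_j\ge0$ such that $Q\prod_ju_j^{t_j}$ is lc at
$0$ and has degree $D$.
\end{claim}

\begin{proof}
A homogeneous product that is lc at $0$ has degree at most $D$, because
$|u|^{-2D}$ is not integrable near $0$. Fix a log resolution of the factors of
$Q$ together with $u_1,\dots,u_D$. By Fact~\ref{fact:centers}(a), the vectors
$t\ge0$ for which $Q\prod u_j^{t_j}$ is lc at $0$ are the rational points of a
non-empty rational polytope. Choose a vertex $t$ that maximizes $\sum t_j$, and
let $Q'$ be the corresponding product. By homogeneity, $Q'$ is lc at every
point.

No single $t_j$ can be increased. So for each $j$ there is a divisor $Z_j$ with
$0\in\pi(Z_j)$ and $a_{Z_j}(Q')=0$ along which $u_j$ vanishes. The lc centers
$\pi(Z_1),\dots,\pi(Z_D)$ have intersection $\{0\}$. Repeated use of
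Fact~\ref{fact:centers}(b) shows that $\{0\}$ is an lc center. Let $Z$ be a
divisor, on some model, with image $\{0\}$ and $a_Z(Q')=0$, and let $m$ be the
order of $Q'$ along $Z$.

Suppose that $\eta=D-\deg Q'$ is positive, and consider
$(|Q'|\,|u|^\eta)^{-2\tau}$ for $0<\tau<1$. Its integral over the shell
$2^{-k-1}\le|u|\le2^{-k}$ is finite, and by homogeneity it is proportional to
$2^{-2D(1-\tau)k}$. So this function is integrable near $0$. Now pull the
integral back to a neighborhood of a general point of $Z$, where $Z$ has a local
equation $w=0$. Including the Jacobian, the integrand is at least a constant
times $|w|^{2(m-1)-2\tau(m+\eta)}$. For $\tau$ close to $1$ the exponent is less
than $-2$, and the integral diverges. This contradiction shows that $\eta=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
Since $\lead F\le\one$, the monomial $z^{\lead F}$ is lc at $0$. Give the
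variables $z_b$ rapidly decreasing weights. Then $z^{\lead f}$ is the monomial
of lowest weight in $\init f$, for each of the finitely many factors $f$ of
$F$. By Fact~\ref{fact:semi}, $\init F$ is lc at $0$.

Let $\lambda_1,\dots,\lambda_D$ be a basis of $\Lambda$. A graded polynomial has
the form
\begin{equation}\label{eq:descend}
f=x^y\,\tilde f(x^{\lambda_1},\dots,x^{\lambda_D}),
\end{equation}
where $\tilde f$ is a Laurent polynomial. The linear parts $\ip{\lambda_j,z}$
of the series $x^{\lambda_j}-1$ are independent, so $\init f$ is a polynomial in
them. Choose relations $\gamma_1,\dots,\gamma_D$ of $\ell_1$ norm at most $\ell$
that form a basis of $V^\perp$, and put $u_j=\ip{\gamma_j,z}$. Then $\init F$ is
a product of homogeneous polynomials in $u_1,\dots,u_D$. By Fubini's theorem,
such a product is lc at $0\in\C^B$ exactly when it is lc at $0\in\C^D$.

Apply Claim~\ref{cl:complete} to $\init F$. The exponents satisfy
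$\sum t_j=D-\mult F$. Write $\gamma_j=\gamma_j^+-\gamma_j^-$ for the splitting
into positive and negative parts, and set
\[
F_3=\prod_{j=1}^D\big(x^{\gamma_j^+}-x^{\gamma_j^-}\big)^{t_j}.
\]
The $j$th binomial is graded, has width $\|\gamma_j\|_1\le\ell$, and has lowest
homogeneous part $u_j$. So $\init(FF_3)$ is lc at $0$ and has degree $D$.
Fact~\ref{fact:semi}, with all weights equal to $1$, shows that $FF_3$ is lc.
\end{proof}

\subsection{Automatic boundedness}\label{sec:bounded}

We use Banaszczyk's transference theorem \cite{Ban}: if every non-zero vector in
the dual of a lattice of rank $k$ has length at least $1/T$, then the lattice
contains $k$ independent vectors of length at most $kT$.

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
The space $V$ is a sum of irreducible $\Q G$-submodules. Let $M$ be one of them,
of dimension $m\le d$. It suffices to show that $M$ lies in the span of the
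integer-valued functions in $V$ that are bounded by $m^2\ell^m$.

Let $\delta_b\in M^*$ be evaluation at $b$, and let $L$ be the lattice generated
by the $\delta_b$. It is $G$-invariant. Give $L\otimes\R$ a $G$-invariant inner
product, scaled so that $\det L=1$. The dual lattice $L^*$ lies in $M$.

Every sublattice of $L$ has determinant at least $1$. To see this, consider the
sublattices of least determinant, where the zero lattice has determinant $1$.
They are primitive. The inequality
$\det(L_1\cap L_2)\det(L_1+L_2)\le\det L_1\det L_2$ shows that they are closed
under intersection. The smallest of them is therefore $G$-invariant. By
irreducibility it is $0$ or $L$, so the least determinant is $1$.

Fix $b_0\in B$, and for each $b$ choose $\pi_b\in G$ with $\pi_b(b_0)=b$. For a
relation $\gamma$ with $\|\gamma\|_1\le\ell$, the operator
$A_\gamma=\sum_b\gamma_b\pi_b$ maps $L$ into $L$ and has norm at most $\ell$.
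Let $L_0\subset L$ be the common kernel of these operators. It contains
$\delta_{b_0}$, because $A_\gamma\delta_{b_0}=\sum_b\gamma_b\delta_b=0$.

Suppose that $L'\subset L$, and that $L''=L'\cap\ker A_\gamma$ has corank $k$ in
$L'$. Then
\[
1\le\det(A_\gamma L')\le\ell^k\,\frac{\det L'}{\det L''}.
\]
Intersecting the kernels one at a time, we get $\det L_0\le\ell^m$.

A primitive vector of $L_0^*$ with kernel $L''\subset L_0$ has length
$\det L''/\det L_0\ge\ell^{-m}$. By transference, $L_0\otimes\Q$ is spanned by
vectors $u\in L_0$ of length at most $m\ell^m$. Non-zero vectors of $L$ have
length at least $1$, so $M$ is spanned by vectors $w\in L^*$ of length at most
$m$. For such $u$ and $w$, the function $b\mapsto\ip{w,\pi_bu}$ is
integer-valued and bounded by $m^2\ell^m$. It is orthogonal to every relation of
norm at most $\ell$, so it lies in $V$. Finally, every $f\in M$ equals
$b\mapsto\ip{f,\pi_b\delta_{b_0}}$, which is a linear combination of these
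functions.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:signed} from the
lemmas}\label{sec:combine}

The first four lemmas give an exact rounding statement. Put
\[
E=C_0\,\ell\Big(r-d+\frac{r\log H}{\log\ell}\Big),
\]
where $C_0$ is a large enough universal constant.

\begin{claim}\label{cl:round}
Let $p\in\Z^B+V^\perp$ satisfy $3E/|B|\le p_b\le1/2$ for all $b$. Then
$1_T-p\in V^\perp$ for some $T\subset B$.
\end{claim}

\begin{proof}
Let $F=F_1F_2F_3$ be given by Lemmas~\ref{lem:one}, \ref{lem:two}
and~\ref{lem:three}. Since $\sqrt\ell=O(\ell/\log\ell)$, we have
$\wid(F_2F_3)\le E$. Thus $F$ is graded and lc, $\mult F=D$, and the numbers
$\theta=\deg F/|B|$ and $\omega=\wid F/|B|$ satisfy
\[
1\le\theta\le1+\frac E{|B|},\qquad\omega\le\frac94+\frac E{|B|}.
\]
Let $G$ act by permuting the variables, and put
$F^*=\prod_{\pi\in G}(\pi F)^{1/|G|}$. This product is graded and has
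multiplicity $D$. It is lc by H\"older's inequality. Its polytope $P=P(F^*)$ is
the Minkowski average of the polytopes $\pi P(F)$. By transitivity,
$P\subset[0,\omega]^B$ and $\theta\one\in P$.

Extend $\lambda_1,\dots,\lambda_D$ to a basis of $\Z^B$. The corresponding
monomials are local coordinates at $\one$. Hence replacing each factor $f$ of
$F^*$ by the Laurent polynomial $\tilde f$ of \eqref{eq:descend} gives an lc
product in $D$ variables with multiplicity $D$. The map $e_j\mapsto\lambda_j$
carries its Newton polytope to a translate of $P$. So Lemma~\ref{lem:cover}
gives
\[
P+\Lambda=\theta\one+V^\perp.
\]

Take $y_0\in\Z^B$ with $y_0-p\in V^\perp$. By the last display, some
$y\in y_0+\Lambda$ has $y-p+\theta\one\in P$. The hypothesis gives
$E/|B|<p_b$ and $E/|B|\le1/6$. Hence, for every $b$,
\[
-1<p_b-\theta\le y_b\le p_b-\theta+\omega\le\frac12-1+\frac94+\frac16<2.
\]
Thus $y$ is the indicator vector of a set.
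\end{proof}

If $N\le|B|/2$ is admissible, we apply the claim with $p=\frac N{|B|}\one$. If
$N>|B|/2$, we pass to complements, replacing a signed solution $y$ by $\one-y$.
So there is a solution of every admissible size $N$ with
\begin{equation}\label{eq:threeE}
\min(N,|B|-N)\ge3E.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The choice $(r,H)=(d,6K^2)$ gives $E=O(\ell d\log(2K)/\log\ell)$. By
Lemma~\ref{lem:bounded} we may also replace $K$ by $d^{5/2}\ell^d$, which gives
$E=O(\ell d^2)$. Use the better choice in \eqref{eq:threeE}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
Now only symmetry is assumed. The bound \eqref{eq:growth} still holds with
$(r,H)=(d,6K^2)$. We claim that it also holds with $(r,H)=(d^2,6d^3)$. Let
$\rho$ be the orthogonal representation of $G$ on $\R^B/V^\perp$. It preserves a
lattice, so its character is integer-valued. Choose $\pi_b\in G$ with
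$\pi_b(b_0)=b$. The class of $y\in\Z^B$ modulo $\Lambda$ is determined by the
operator $\sum_by_b\rho(\pi_b)$, as we see by applying it to the class of
$e_{b_0}$. The squared Hilbert--Schmidt distance between two such operators is
an integer, and the norm of each is at most $\|y\|_1\sqrt d$. Comparing volumes
in dimension $d^2$ gives $g(k)\le(1+2k\sqrt d)^{d^2}$, which proves the claim.

By \eqref{eq:growth2} there is an integer $s'=O(s)$ with $g(s')<2^{s'}$. Let
$B_0\subset B$ be maximal subject to its subsets lying in distinct classes
modulo $\Lambda$. Then $|B_0|<s'$. By maximality, each $e_b$ differs from a
vector in $\{0,\pm1\}^{B_0}$ by a relation of norm at most $s'$.

Put $\ell=2\nu+s'$, and let $V'\supset V$ be the space of rational functions on
$B$ that are orthogonal to all relations of norm at most $\ell$. It satisfies
both hypotheses of Theorem~\ref{thm:main}. By the previous paragraph,
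$\dim V'\le s'$, and the function $g$ of $V'$ is at most $(2k+1)^{s'}$. So $V'$
satisfies \eqref{eq:growth} with $(r,H)=(s',6s')$, which gives $E=O(\ell s')$.

Let $y$ be the given signed solution. Then $y-\frac{N_0}{|B|}\one$ is the
average of the relations $y-\pi y$ over $\pi\in G$, and each of these has norm
at most $\ell$. So all multiples of $N_0$ are admissible for $V'$. Apply
\eqref{eq:threeE} to $V'$, and note that a solution for $V'$ is a solution for
$V$.
\end{proof}

\section{Sharpness of the bound}\label{sec:sharp}

We prove Theorem~\ref{thm:sharp}. It suffices to construct small spaces
$V_1\subset\Q^{B_1}$ with an admissible size $N_1$ for which no signed solution
is non-negative. Given such a space, let $B=B_1\times[m]\times[M]$. Let $V$
consist of the functions that ignore the third coordinate and lie in $V_1$ for
each value of the second. Then $\dim V=m\dim V_1$, and the symmetry and the
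parameters $K$ and $\ell$ are inherited. The size $N=mN_1$ is admissible, and
$N\le|B|/2$ when $M$ is large. A solution of size $N$ would give a non-negative
signed solution of size $N_1$ for $V_1$.

In both examples we describe $V_1$ as a space of linear functionals of
$y\in\Q^{B_1}$.

\subsection{Large rows}

Assume (i). Let $L=\lfloor(\ell-4)/8\rfloor\ge1$. Let $p$ be the largest prime
with $2(p-1)\le d$ and $\ell^{p-2}\le K$. Then $p\ge3$, and Bertrand's postulate
gives $p\ge c\min\{d,\log(2K)/\log\ell\}$.

Let $B_1=\F_p^*\times\F_p$. Identify $y$ with the tuple of elements
$y_a=\sum_xy(a,x)z^x$ of $\Q[z]/(z^p-1)$, for $a\in\F_p^*$. Let $\zeta$ be a
primitive $p$th root of unity and $\chi$ the Legendre symbol. Put
\[
A_a=L+1-Lz^a,\qquad\alpha_a=A_a(\zeta),\qquad
\beta_a=\prod_{a'\ne a}\alpha_{a'},\qquad
\Phi(y)=\sum_a\chi(a)\beta_a\,y_a(\zeta).
\]
The $\alpha_a$ are pairwise coprime in $\Z[\zeta]$. Indeed, a prime ideal that
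contains two of them contains $L$ or $1-\zeta$, and $\alpha_a\equiv1$ modulo
each of these.

Let $V_1$ be spanned by the functionals $y_a(1)$ and by the coordinates of
$\Phi(y)$ in the basis $1,\zeta,\dots,\zeta^{p-2}$. It contains the constants
and has dimension at most $2(p-1)$. Its rows have norm at most
$1+\sqrt{p-1}\,(2L+1)^{p-2}\le\ell^{p-2}\le K$. The permutation
$(a,x)\mapsto(ja,jx+t)$ changes $\Phi$ to $\chi(j)\zeta^t\sigma_j(\Phi)$, where
$\sigma_j$ is the automorphism $\zeta\mapsto\zeta^j$. So these permutations form
a transitive group of symmetries.

Each $A_a$ is invertible over $\Q$, so we can write $y_a=A_au_a$. Then
$y\in V_1^\perp$ if and only if $u_a(1)=0$ for all $a$ and $\sum\chi(a)u_a=0$.
This space is spanned by the tuples in which two of the $u_a$ equal
$\pm(z^j-z^{j+1})$ and the others vanish. The corresponding relations have norm
at most $4(2L+1)\le\ell$.

The signed solutions of size $(p-1)k$ are the integer vectors with $\Phi(y)=0$
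and $y_a(1)=k$ for all $a$. The choice $y_a=kA_a$ shows that all these sizes are
admissible. Let $k=Lp-1$, and suppose that $y$ is a non-negative signed solution
of this size. Since $\Phi(y)=0$, coprimality implies that $\alpha_1$ divides
$y_1(\zeta)$. Multiplication by $A_1$ fixes $1+z+\dots+z^{p-1}$, so $y_1=A_1u$
with $u=\sum u_jz^j$ integral. As $\sum u_j=k$ is not divisible by $p$, the
$u_j$ are not all equal. Choose $j$ modulo $p$ such that $u_j$ is minimal and
$u_{j-1}>u_j$. Then
\[
0\le y(1,j)=u_j-L(u_{j-1}-u_j)\le u_j-L.
\]
So every coefficient of $u$ is at least $L$, and $k\ge Lp$. This is a
contradiction.

With $N_1=(p-1)(Lp-1)$ and $m=\lfloor d/(2p-2)\rfloor$ we get $N\ge c\ell dp$,
as required.

\subsection{Small rows}

Assume (ii). Let $B_1=(\Z/2n)^*\times\Z/2n$, and let $\zeta$ be a primitive
$2n$th root of unity. Coordinates on $\Z[\zeta]$ refer to the basis
$1,\zeta,\dots,\zeta^{n-1}$, so multiplication by $\zeta$ is a signed
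permutation. For odd $a$ put
\[
Y_a=\sum_xy(a,x)\zeta^x,\qquad\alpha_a=L-\zeta^a,\qquad
\beta_a=\frac{L^n+1}{\alpha_a}=\sum_{j=0}^{n-1}L^{n-1-j}\zeta^{aj}.
\]
The product of the $\alpha_a$ is $L^n+1$. They are pairwise coprime: a prime
ideal containing two of them must be $(1-\zeta)$, and $\alpha_a\equiv1$ modulo
this ideal because $L$ is even.

Let $V_1$ be spanned by the functionals $y(a,x)+y(a,x+n)$ and by the coordinates
of $\alpha_aY_a-\alpha_{a+2}Y_{a+2}$ for $a=1,3,\dots,2n-3$. It contains the
constants and has dimension at most $2n^2$. Its rows have squared norm at most
$1+2(L^2+1)\le K^2$. As before, the maps $(a,x)\mapsto(ja,jx+t)$ with $j$ odd
form a transitive group of symmetries.

An integer vector $y$ is a signed solution of size $n^2k$ exactly when all the
sums $y(a,x)+y(a,x+n)$ equal $k$ and all the products $\alpha_aY_a$ are equal.
By coprimality, the second condition says that $Y_a=u\beta_a$ for some
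$u\in\Z[\zeta]$. The coordinates of $Y_a$ are the differences
$y(a,x)-y(a,x+n)$. So a pair $(k,u)$ occurs exactly when all coordinates of all
the $u\beta_a$ have the parity of $k$.

The pairs $(0,2\zeta^j)$ give relations that span $V_1^\perp$ and have norm at
most $2n\sum_{i<n}L^i\le\ell$. For $u=1+\zeta+\dots+\zeta^{n-1}$ all the
coordinates are odd, so $n^2k$ is admissible for every odd $k$. If $k$ is odd
and $y\ge0$, then $u\ne0$ and the coordinates of $Y_1$ are at most $k$ in
absolute value. Since $\alpha_1Y_1=(L^n+1)u$, this forces
$L^n+1\le(L+1)k$.

The last inequality fails when $k$ is the largest odd integer that is at most
$L^{n-1}/2$. For this $k$ we have $N_1=n^2k\ge n\ell/16$. With
$m=\lfloor d/2n^2\rfloor$ we get $N\ge\ell d/(64n)$. Since
$\log(2K)/\log\ell\le4/n$, this completes the proof of
Theorem~\ref{thm:sharp}.

\section{Summary and open problems}\label{sec:summary}

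Under symmetry and short relations, the divisibility condition is sufficient
from size $C\ell d\min\{d,\log(2K)/\log\ell\}$ on. This is the true order of the
worst-case threshold whenever $d\ge4$ and $K\ge\ell\ge12$. For $K<\ell$ we have
matched it only along the parameters in Theorem~\ref{thm:sharp}(ii). The lower
bounds concern the largest admissible size that fails, not the size of the
smallest solution.

Particular spaces may do better than the worst case. The rows for orthogonal
arrays and permutations are dense, and this causes the factor $\log(en/t)$ in
Theorems~\ref{thm:OA} and~\ref{thm:perms}. More generally, does $C\ell d$
suffice whenever $V$ has a basis with entries in $\{0,\pm1\}$? We also do not
know whether the term $s^2$ in Theorem~\ref{thm:signed} is needed.

Finally, our proof neither counts the solutions nor finds one. The product
$F_1$ has a factor for every subset of $B$, and Lemma~\ref{lem:cover} is an
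existence statement. It would be interesting to have an efficient algorithm that
works down to the threshold \eqref{eq:main}.

\end{document}
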